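# The Isomorphism Problem for Group Algebras of Polycyclic-by-Finite Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a polycyclic-by-finite group without nontrivial finite normal subgroups, for instance a torsion-free one. We prove that in characteristic zero no other group has a group algebra isomorphic, or even Morita equivalent, to that of $G$. Over an algebraically closed field, every such Morita equivalence comes from a group isomorphism and a character.

A finite group is determined neither by its complex group algebra nor by its integral group ring [He]. For torsion-free groups the classical approach goes back to Higman [Hi]: if every unit of $kG$ is a scalar multiple of a group element, then $G=(kG)^*/k^*$. This covers poly-$\mathbb Z$ groups. However, Gardam found nontrivial units for a torsion-free polycyclic group, first in characteristic 2 [G1] and then over $\mathbb C$ [G2]. So this approach fails already for polycyclic-by-finite groups, the only groups known to have Noetherian group algebras. To my knowledge the isomorphism problem has remained open for torsion-free groups of this class. The analogous question for $C^*$-algebras has a positive answer for finitely generated torsion-free nilpotent groups of class two [ER] and for wallpaper groups [CLMW], and a negative answer for general torsion-free groups [CHS]. Those results concern $*$-isomorphisms and do not apply here. We solve the algebraic problem in characteristic zero, and determine all Morita equivalences as well, in Theorem 1.2.

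The idea comes from Shoji and Xi [SX]. They distinguish an affine Hecke algebra from the group algebra of the extended affine Weyl group by matching central characters and comparing the quotient algebras at particular ones. We make such a comparison in codimension one (Proposition 2.1). Since the center of $kG$ may be just $k$, we apply it to the centers of infinitely many quotients of $kG$. The main new step is an estimate, uniform in the quotient, which lifts the information back to $kG$ (Lemma 3.5). The quotient through the trivial one-dimensional representation then fixes the integral structure.

## 1. Polycyclic-by-finite groups

**1.1.** Let $k$ be an algebraically closed field of characteristic zero. Isomorphisms, bimodules and Morita equivalences are linear over the coefficient ring. Let $\mathcal P$ be the class of polycyclic-by-finite groups with no nontrivial finite normal subgroup. It contains the torsion-free polycyclic-by-finite groups and the crystallographic groups, in particular the extended affine Weyl groups of [SX].

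A Morita equivalence between $kG$ and $kG'$ is given by an invertible $(kG,kG')$-bimodule $M$. Call $M$ *standard* if some $u\in M$ is a basis of $M$ on both sides and satisfies $k^*Gu=uk^*G'$. In that case
$$ug'=\chi(g')\beta(g')u\qquad(g'\in G')$$
for a group isomorphism $\beta:G'\to G$ and a character $\chi:G'\to k^*$.

**Theorem 1.2.** *Let $G\in\mathcal P$ and let $G'$ be any group.*

(a) *Every invertible $(kG,kG')$-bimodule is standard.*

(b) *If $RG$ and $RG'$ are Morita equivalent for some integral domain $R$ of characteristic zero, then $G\cong G'$.*

(c) *Every isomorphism $kG'\to kG$ has the form $g'\mapsto\chi(g')u^{-1}\beta(g')u$, where $u$ is a unit of $kG$. Moreover,*
$$\operatorname{Pic}(kG)=\operatorname{Out}(kG)\cong\operatorname{Hom}(G,k^*)\rtimes\operatorname{Out}(G).$$

*Remark.* The hypothesis on finite normal subgroups cannot be dropped, as the two groups of order 4 show. Part (a) fails in characteristic 2. There the group algebra of the infinite dihedral group is $k\langle x,y\rangle/(x^2,y^2)$, and rescaling $x$ moves the central element $xy+yx$, which standard automorphisms fix. We make no claim about (b) in positive characteristic.

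**1.3.** For the facts in (a) and (b) below see [MR, P1, P2].

(a) If $G$ is polycyclic-by-finite, then $kG$ is Noetherian and its Krull dimension is the Hirsch length $h(G)$. A group algebra is prime if and only if the group has no nontrivial finite normal subgroup. In that case its twisted group algebras over fields are prime too. A crossed product of a semiprime $k$-algebra by a finite group is semiprime. If $N$ is poly-$\mathbb Z$, its twisted group rings over domains are domains, and $(kN)^*=k^*N$.

(b) The class $\mathcal P$ is closed under taking normal subgroups. For $G\in\mathcal P$, the elements with finite conjugacy class form a free abelian group $\Delta=\Delta(G)$ of finite rank. An element of $kG$ commuting with a subgroup of finite index lies in $k\Delta$.

We need two consequences.

(c) *Let $G\in\mathcal P$ and $0\ne w\in kG$. If $wg\in k^*Gw$ for all $g\in G$, then $w\in G\cdot k\Delta$ and $w\,kG=kG\,w$. If $w$ is also a unit, then $w\in k^*G$.*

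Let $S\subset G$ be the support of $w$. The finite set $S^{-1}S$ is invariant under conjugation, so it lies in $\Delta$. Thus $w=hz$ with $h\in G$ and $z\in k\Delta$. Each conjugate of $z$ lies in $k^*Gz\cap k\Delta=k^*\Delta z$, so $z\,kG=kG\,z$. The last assertion follows from $(k\Delta)^*=k^*\Delta$.

(d) *If $G\in\mathcal P$ and $\Delta$ is central, then $kG/\pi kG$ is prime for each prime element $\pi$ of $k\Delta$.*

This ring is a twisted group ring of $G/\Delta$ over a domain. Suppose that $W/\Delta$ is a finite normal subgroup of $G/\Delta$. By Schur's theorem $[W,W]$ is finite, hence trivial. So $W$ is abelian, and it is torsion-free since its torsion subgroup is finite and normal in $G$. It has a central subgroup of finite index, so it is central. Hence $W=\Delta$, and (a) applies.

**1.4.** For $G\in\mathcal P$, let $b$ be the largest Hirsch length of a virtually abelian quotient of $G$. If $G\ne1$, then $b\ge1$. Choose $G_0\lhd G$ such that $G/G_0\in\mathcal P$ is virtually abelian of Hirsch length $b$. Put
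$$A=\Delta(G/G_0)=G_1/G_0\cong\mathbb Z^b .$$
The finite group $G/G_1$ acts faithfully on $A$, and $kG_1$ is graded by $A$. For a vector or matrix $x$ over an $A$-graded algebra, $\operatorname{supp}x\subset A$ denotes the set of degrees occurring in its entries. Fix a Euclidean norm on $A_{\mathbb R}$.

Choose a normal subgroup $N\subset G_1$ of finite index in $G$ with a series $1\subset\Delta\subset\dots\subset N$ whose terms are normal in $G$ and whose factors are free abelian. Put $N_0=N\cap G_0$. Primes indicate the corresponding objects for $G'$.

Over a Noetherian domain, call a submodule *saturated* if the quotient is torsion-free. Call a module *reflexive* if it is isomorphic to a saturated submodule of a free module of finite rank. Equivalently, it is the kernel of a map between two such free modules.

**1.5.** Let $G,G'\in\mathcal P$. Let $M=\bigoplus_{\omega\in\Omega}M_\omega$ be an invertible $(kG,kG')$-bimodule whose summands are nonzero and are permuted by both groups.

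(a) *If $\Omega$ is finite, then each of $G$ and $G'$ is transitive on $\Omega$.*

The projection onto the sum over a $G'$-orbit is left multiplication by an idempotent of $kG$. This idempotent commutes with the kernel of the action of $G$ on $\Omega$. So it lies in the domain $k\Delta$ and equals 1. The argument for $G$ is symmetric.

(b) *Suppose that the actions factor through simply transitive actions of $G/H$ and $G'/H'$. Then each $M_\omega$ is an invertible $(kH,kH')$-bimodule. If one of them is standard, so is $M$.*

We have $M=kG\otimes_{kH}M_\omega$, so $M_\omega$ is finitely generated projective over $kH$. It is a generator, because $M=\bigoplus M_\omega g'$ is a sum of copies of it. Its endomorphisms extend to $M$. They are therefore given by the elements of $kG'$ preserving $M_\omega$, and these form $kH'$. Thus $M_\omega$ is invertible.

Suppose that $u\in M_\omega$ is as in 1.1. Then $u$ is a basis of $M$ on both sides. For $g'\in G'$ we have $ug'=wgu$ with $g\in G$ and $w$ a unit of $kH$. Since $g'$ normalizes $H'$, the unit $w$ normalizes $k^*H$. By 1.3(c), $w\in k^*H$. Hence $M$ is standard.

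## 2. Centers and ideals

Call a crossed product $R=E*F$ of a Noetherian algebra $E$ by a finite group $F$ *toric* if the following conditions hold.

(i) The center $C$ of $E$ is a Laurent polynomial ring, and $E$ is free over $C$.

(ii) The group $F$ acts faithfully on the lattice $C^*/k^*$.

(iii) The ring $E/\pi E$ is prime for each prime element $\pi\in C$.

The first part of the next proof follows the familiar principle that an order remembers an orbifold structure on its center; compare [CI].

**Proposition 2.1.** *Let $R=E*F$ and $R'=E'*F'$ be toric, and let $M$ be an invertible $(R,R')$-bimodule. Then $M=\bigoplus_\theta M_\theta$, where $\theta$ runs over finitely many isomorphisms $C'\to C$ and*
$$M_\theta=\{m\in M\mid mc'=\theta(c')m\ \text{ for all }c'\in C'\}.$$

*Proof.* By (i) and (ii), the centers of $R$ and $R'$ are $C^F$ and $C'^{F'}$. The bimodule identifies them. Call the common center $Z$ and its fraction field $K$.

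Let $\mathfrak p$ be a height one prime of $Z$, with ramification index $e$ in $C$. Let $\pi$ generate the Jacobson radical of the semilocal principal ideal domain $C_{\mathfrak p}$. By (iii) and 1.3(a), the ring
$$R_{\mathfrak p}/\pi R_{\mathfrak p}=(E_{\mathfrak p}/\pi E_{\mathfrak p})*F$$
is semiprime. Hence $\pi$ generates the nilradical of $R_{\mathfrak p}/\mathfrak pR_{\mathfrak p}$, and this nilradical has nilpotency index $e$. Morita equivalence matches ideals and preserves their products. Therefore
$$e=e',\qquad \pi M_{\mathfrak p}=M_{\mathfrak p}\pi'.\tag{1}$$

Embed the fraction fields $K_1,K_1'$ of $C,C'$ in an algebraic closure of $K$. Let $Y$ be the normalization of $\operatorname{Spec}Z$ in $K_1K_1'$. By (1) and Abhyankar's lemma, $Y\to\operatorname{Spec}C$ is unramified in codimension one. By purity of the branch locus it is étale. In characteristic zero, a connected finite étale cover of a torus is an isogeny of tori (see [SGA] for these facts).

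Thus $\operatorname{Gal}(K_1K_1'/K_1)$ acts on $Y$ by translations. It therefore acts trivially on $\mathcal O(Y)^*/k^*$, which contains $C'^*/k^*$. This Galois group embeds in $F'$, so it is trivial by (ii). By symmetry $K_1=K_1'$. We may now identify $C'$ with $C$ over $Z$ and take $\pi'=\pi$.

The algebra $K_1\otimes_KK_1$ acts on $M\otimes_ZK$. Identify it with $\prod_FK_1$ by $x\otimes y\mapsto(xf(y))_{f\in F}$. It remains to show that its idempotents preserve $M$. Since $M$ is projective over $C$, we have $M=\bigcap_{\mathfrak p}M_{\mathfrak p}$, so we may localize at a height one prime $\mathfrak p$.

By (1), $M_{\mathfrak p}$ is preserved by the $C_{\mathfrak p}$-subalgebra $O\subset\prod_FC_{\mathfrak p}$ generated by $1\otimes C_{\mathfrak p}$ and
$$\pi^{-1}\otimes\pi=(f(\pi)/\pi)_{f\in F}.$$
Let $\mathfrak q$ be a maximal ideal of $C_{\mathfrak p}$ and let $f_1\ne f_2$. If $1\otimes C_{\mathfrak p}$ does not separate these two coordinates modulo $\mathfrak q$, then $f_1f_2^{-1}$ lies in the inertia group of $\mathfrak q$. That group acts faithfully on $\mathfrak q/\mathfrak q^2$, so $f_1(\pi)/f_2(\pi)\not\equiv1\pmod{\mathfrak q}$. Thus $O$ separates all coordinates modulo every $\mathfrak q$. By Nakayama's lemma, $O=\prod_FC_{\mathfrak p}$. ∎

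**Corollary 2.2.** *Let $G,G'\in\mathcal P$. Every invertible $(kG,kG')$-bimodule has a decomposition as in 1.5(b), with $H=C_G(\Delta)$ and $H'=C_{G'}(\Delta')$.*

*Proof.* The center of $kH$ is $k\Delta$, and $kG=kH*(G/H)$ is toric by 1.3(d). The same holds for $G'$. The groups $G/H$ and $G'/H'$ permute the nonzero $M_\theta$ freely, and transitively by 1.5(a). ∎

The next lemma belongs to the known theory of polycyclic group algebras as maximal orders [Br]. We include a proof, whose last step is McCoy's argument for zero divisors in polynomial rings.

**Lemma 2.3.** *Let $N$ be poly-$\mathbb Z$, let $D$ be the division ring of fractions of $kN$, and let $J\ne0$ be an ideal of $kN$. Put $J^*=\{q\in D\mid Jq\subset kN\}$. Then*
$$\{x\in D\mid xJ^*\subset kN\}=kN\,z\quad\text{for some nonzero }z\in k\Delta(N).$$

*Proof.* Call a nonzero ideal *closed* if it has the form $\{x\in D\mid xQ\subset kN\}$ for some subset $Q\subset D$. The left side above is such an ideal, so we may assume that $J$ is closed. If $kN\,x$ is a nonzero two-sided ideal, then each $xg$ also generates it as a left ideal. Since the units of $kN$ are trivial, 1.3(c) applies to $x$. So it suffices to show that $J$ is a principal left ideal.

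Use induction on $h(N)$, and write $N=H\rtimes\langle t\rangle$. Let $D_0$ be the division ring of $kH$ and let $P=D_0[t,t^{-1}]$ be the skew Laurent ring. Then $PJ=Pf$, where $f$ is a polynomial in $t$ of some degree $w$ with constant term 1. Put $Y=\{d\in D_0\mid df\in J\}$.

The set $Yf$ consists of the elements of $J$ with degrees in $[0,w]$, and $Y$ is the set of their constant terms. So $Y$ is a nonzero ideal of $kH$. It is closed, since $df\in J$ means that $d$ multiplies the coefficients of all elements of $fJ^*\subset P$ into $kH$. By induction, $Yf=kH\,x$ for some $x$.

This set is stable under right multiplication by $H$ and conjugation by $t$. So $kN\,x$ is an ideal, and it equals $x\,kN$ by 1.3(c). Hence $J_1=xJ^*$ is an ideal of $kN$, and
$$J=\{d\in P\mid dJ_1\subset kN\}\,x,\qquad \{d\in D_0\mid dJ_1\subset kN\}=kH.\tag{2}$$

Suppose that $dJ_1\subset kN$ for some $d\in P\setminus kN$, and choose $d$ with the fewest terms. Let $j\in J_1$ have top term $j_m$. The top term of $dj_m$ lies in $kN$, and $dj_mJ_1\subset kN$. By minimality, $dj_m\in kN$. Repeating this with $j-j_m$, we see that $d$ multiplies every term of $j$ into $kN$. Hence each term of $d$ multiplies $J_1$ into $kN$. The second equality in (2) now gives $d\in kN$, a contradiction. So $J=kN\,x$. ∎

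**Lemma 2.4.** *Let $G\in\mathcal P$ with $\Delta$ central, and let $M$ be an invertible $(kG,kG')$-bimodule. If a nonzero sub-bimodule $M^\circ$ is reflexive over $kN$, then $M^\circ=zM$ for some $z\in k\Delta$.*

*Proof.* Write $M^\circ=IM$ for an ideal $I$. The algebra $kG$ is free over the factorial ring $k\Delta$. After dividing by a greatest common divisor, we may assume that $I\not\subset\pi kG$ for every prime element $\pi\in k\Delta$. We show that then $M^\circ=M$.

If a prime Noetherian ring is free of finite rank over a Noetherian subdomain, then every nonzero ideal meets that subdomain. Indeed, the ideal contains a regular element and so has full rank. In particular $J=I\cap kN\ne0$.

Embed $M^\circ$ as a saturated submodule of $(kN)^r$. Since $JM\subset M^\circ$, the embedding extends to $M\subset(J^*)^r$. Lemma 2.3 gives a nonzero $z\in k\Delta$ with $zM\subset M^\circ$. Choose such a $z$ with the fewest prime factors.

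Suppose that a prime $\pi$ divides $z$. Then the image of $zM$ in
$$M^\circ/\pi M^\circ\subset(kN/\pi kN)^r$$
is nonzero and is killed by $I$. But by 1.3(d), the image of $I$ in $kG/\pi kG$ contains a nonzero element of the domain $kN/\pi kN$. This is a contradiction, so $z$ is a unit. ∎

## 3. Some particular quotient algebras

In this section $G,G'\in\mathcal P$, and $M$ is an invertible $(kG,kG')$-bimodule.

**3.1.** Let $L\lhd G$ have finite index in $G_0$. Let $\epsilon$ be the sum of a $G_1$-orbit of primitive central idempotents of $k[G_0/L]$. We call
$$E=\epsilon k[G_1/L]$$
a *block*. It is an $A$-graded quotient of $kG_1$ with no proper nonzero graded ideal. Its degree zero part $E_0$ is finite dimensional. The trivial representation factors through the block $kA$.

The center $C$ of $E$ is graded, its nonzero homogeneous elements are units, and $C_0=k$. Hence $C\cong k[\Lambda]$ for a subgroup $\Lambda\subset A$. This subgroup has finite index, because the center of $G_1/L$ has finite index. So $E$ has a finite homogeneous basis over $C$.

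The radical of the trace form of $E$ over $C$ is a graded ideal not containing 1, so it is zero. The discriminant is then nonzero and homogeneous, hence a unit. Thus $E$ is an Azumaya algebra over $C$.

Let $G_\epsilon$ be the stabilizer of $\epsilon$. It follows that
$$R_\epsilon=\epsilon k[G_\epsilon/L]=E*(G_\epsilon/G_1)$$
is toric. It is prime, since $G_\epsilon/G_1$ acts faithfully on $C$. The algebra $k[G/L]$ is a finite product of algebras $B$, one for each $G$-orbit of such $\epsilon$. Each $B$ is a matrix algebra over $\epsilon B\epsilon=R_\epsilon$.

**Lemma 3.2.** *The algebras $B$ are exactly the prime PI quotients of $kG$ of largest Gelfand–Kirillov dimension. That dimension is $b$.*

*Proof.* Each $B$ is a prime PI algebra of dimension $b$. By Posner's theorem, the image of $G$ in a prime PI quotient is an absolutely irreducible linear group over some field. It is virtually solvable, hence virtually abelian by the theorems of Clifford and Lie–Kolchin. So the quotient has dimension at most $b$.

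Let $L$ be the intersection of $G_0$ with the kernel of this representation. Then $G/L$ is virtually abelian, so $L$ has finite index in $G_0$ by the maximality of $b$. Our algebra is therefore a quotient of some $B$. Proper quotients of $B$ have dimension less than $b$. ∎

As a left $kG_1$-module, write $M=(kG_1)^np$, a space of row vectors, where $p$ is an idempotent matrix. The right action of $g'\in G'$ is given by a matrix $U(g')\in pM_n(kG_1)p$, with $U(1)=p$. We keep these names for the images over a block.

A *slope* is a linear isomorphism $\phi:A'_{\mathbb Q}\to A_{\mathbb Q}$. For $g'\in G_1'$, write $\phi(g')$ for its value on the degree of $g'$.

**Lemma 3.3.** *Over each block $E$, the matrix $p$ is a finite sum of nonzero orthogonal idempotents $e_\phi$, indexed by slopes and commuting with $U(G_1')$, such that each set*
$$\bigcup_{g'\in G_1'}\big(\operatorname{supp}(e_\phi U(g'))-\phi(g')\big)\tag{3}$$
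*is finite. For $E=kA$ these slopes satisfy $\phi(A')\supset A$. For some block they satisfy $\phi(A')\subset A$.*

*Proof.* The description in Lemma 3.2 is Morita invariant. So $M$ matches the quotients $B$ of $kG$ with the quotients $B'$ of $kG'$, and $M_B=B\otimes_{kG}M$ is an invertible $(B,B')$-bimodule. We have
$$E^np=\epsilon M_B=\bigoplus_{\epsilon'}\epsilon M_B\epsilon',$$
and each summand is an invertible $(R_\epsilon,R'_{\epsilon'})$-bimodule.

Proposition 2.1 splits each summand into $(E,kG_1')$-bimodules indexed by isomorphisms $\theta:C'\to C$. On units, $\theta$ induces an isomorphism $\Lambda'\to\Lambda$, hence a slope $\phi$. Let $e$ be the matrix of the projection onto this piece. If $g'$ is central in $G_1'/L'$, then
$$eU(g')=\theta(\epsilon'g')\,e,$$
and $\theta(\epsilon'g')$ is a homogeneous unit of degree $\phi(g')$. Such $g'$ form a subgroup of finite index, which gives the finiteness in (3) for $e$. Let $e_\phi$ be the sum of the projections with slope $\phi$.

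For $E=kA$ we have $\Lambda=A$. For a block whose algebra $B$ corresponds to $B'=k[G'/G_0']$, we have $\Lambda'=A'$. This proves the last two assertions. ∎

The size of (3) depends a priori on $E$. We shall bound it on the blocks in which a certain element is invertible, so we first show that such blocks exist. Specializations of this kind go back to Lichtman and Wehrfritz; see [W].

**Lemma 3.4.** *Every nonzero $s\in kN_0$ is invertible in some block.*

*Proof.* We show that for each nonzero $s\in kN$ there is a nonzero finite dimensional representation $\rho$ of $G$, with finite image, such that $\rho(s)$ is invertible. For $s\in kN_0$, we then take $L=G_0\cap\ker\rho$ and any $\epsilon$ with $\rho(\epsilon)\ne0$. All simple $E_0$-modules occur in $\rho$, so $s$ is invertible in $E_0$.

Use induction along the series in 1.4. Let $H_1\subset H$ be consecutive terms, put $W=H/H_1$, and let $s\in kH$ have components $s_w$ for $w\in W$. Order the group $W$. By induction, choose $\rho$ in which the top component of $s$ is invertible. Then
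$$f=\det\Big(\sum_w\rho(s_w)w\Big)\in kW$$
is nonzero. For a character $\zeta$ of $W$, the operator $(\rho\otimes\zeta)(s)$ has determinant $\zeta(f)$.

By Laurent's theorem [L], the torsion points on a hypersurface of a torus lie in finitely many torsion cosets contained in it. So there are nonzero $w_1,\dots,w_r\in W$ such that each character $\zeta$ of finite order with $\zeta(f)=0$ is trivial on some $w_i$. We construct $\zeta$ of finite order with
$$\zeta(gw_i)\ne1\quad\text{for all }g\in G\text{ and all }i.\tag{4}$$

A normal subgroup $G^*$ of finite index preserves a complete flag in $W\otimes K$, for some number field $K$. After adding finitely many conjugates to the list of the $w_i$, it suffices to obtain (4) for $g\in G^*$. Choose a linear form $\eta_i$ with $\eta_i(w_i)=1$ which vanishes on the largest member of the flag not containing $w_i$. For $g\in G^*$, the number $\eta_i(gw_i)$ is an eigenvalue of $g$ on $W$, hence an algebraic unit.

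Reduce $\eta_i$ modulo a prime of $K$ of degree one at which $\eta_i(W)$ is integral. This gives a character $\zeta_i:W\to\mathbb F_{\ell_i}\cong\mu_{\ell_i}$ which is nontrivial on every element of $G^*w_i$. Choose the $\ell_i$ distinct. Then $\zeta=\prod\zeta_i$ satisfies (4).

Let $H_2\subset H$ be the common kernel of the conjugates of $\zeta$. Since $G/H_2$ is residually finite, the finite group $H/H_2$ embeds in a finite quotient of $G$. Let $\sigma$ be the representation of that quotient induced from $\zeta$. Its restriction to $H$ is a sum of conjugates of $\zeta$. By (4), $(\rho\otimes\sigma)(s)$ is invertible. ∎

The next argument uses leading terms in the manner of Bieri and Groves [BG]. The passage from roots of unity to a generic statement is in the spirit of Di Vizio's work on $q$-difference equations [D]. No result of those papers is needed.

**Lemma 3.5.** *There are a nonzero $s_0\in kN_0$, a finite set $\Phi$ of slopes and a constant $\kappa$ with the following property. If $s_0$ is invertible in a block $E$, then every slope in Lemma 3.3 belongs to $\Phi$, and the set (3) lies in the ball of radius $\kappa$ about 0.*

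*Proof.* First fix $g'\in G_1'$ and write $U^j=U(g'^j)$. Since $M_n(kG_1)$ has finite rank over the Ore domain $kN$, there is a nontrivial relation
$$\sum_{i=0}^md_iU^i=0,\qquad d_i\in kN.\tag{5}$$
Let $\Sigma$ be the set of pairs $(a,i)$ for which the component $d_{i,a}$ of degree $a$ is nonzero. Each $d_{i,a}$ is a nonzero element of $kN_0$ times a group element. Assume that the product of these elements of $kN_0$ is invertible in $E_0$. Then all $d_{i,a}$ are invertible in $E$.

For a linear form $\xi$ on $A_{\mathbb R}$, put $|x|_\xi=\max\xi(\operatorname{supp}x)$, with $|0|_\xi=-\infty$. For $c\in\mathbb R$ and a sequence $y=(y_j)_{j\in\mathbb Z}$ in $M_n(E)$, put
$$\nu(y)=\sup_j\big(|y_j|_\xi-cj\big),\qquad (Ty)_j=\sum_id_iy_{j+i}.$$
Suppose that the supremum is finite and attained, and that $\psi(a,i)=\xi(a)+ci$ is injective on $\Sigma$. Then
$$\nu(Ty)=\nu(y)+\max_\Sigma\psi.\tag{6}$$
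The inequality $\le$ is clear. For equality, let the two maxima on the right occur at $j_0$ and at $(a_0,i_0)$. Among the terms of $(Ty)_{j_0-i_0}$, the term $d_{i_0,a_0}y_{j_0}$ is the only one reaching the bound, so it cannot cancel.

For $\lambda\in A_{\mathbb Q}$, let $e_\lambda$ be the sum of the $e_\phi$ with $\phi(g')=\lambda$. Suppose that $e_\lambda\ne0$. Take $y_j=U^je_\lambda$ and $c=\xi(\lambda)$. The supremum is attained by (3), and $Ty=0$ by (5). By (6), $\psi$ is not injective on $\Sigma$ for any $\xi$. Hence $a+i\lambda=a'+i'\lambda$ for two distinct points of $\Sigma$. So $\lambda$ lies in a finite set independent of $E$.

Now let $\xi$ be injective on $A_{\mathbb Q}$. Choose $c$ different from all $\xi(\lambda)$ with $e_\lambda\ne0$, and such that $\psi$ is injective on $\Sigma$. This excludes only finitely many $c$. Put $e_{<c}=\sum_{\xi(\lambda)<c}e_\lambda$ and
$$y_j=\begin{cases}U^je_{<c},&j\ge0,\\ U^je_{<c}-U^j,&j<0.\end{cases}$$
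By (3), $|y_j|_\xi-cj\to-\infty$ as $|j|\to\infty$. By (5),
$$(Ty)_j=-\sum_{i<-j}d_iU^{i+j}.$$
This vanishes unless $-m\le j<0$, and it is the image of a matrix over $kG_1$ which does not depend on $E$. So (6) gives
$$|y_j|_\xi\le cj+\kappa_1(\|\xi\|+|c|)\qquad(j\in\mathbb Z),$$
with $\kappa_1$ independent of $E$, $\xi$ and $c$.

Let $c$ tend to $\xi(\lambda)$ from above and from below. On each side the sequence $y$ is eventually independent of $c$, and the difference of the two sequences is $(U^je_\lambda)_j$. Therefore
$$|U^je_\lambda|_\xi\le j\xi(\lambda)+\kappa_1(1+\|\lambda\|)\|\xi\|.$$
The forms $\xi$ considered are dense. So $\operatorname{supp}(U^je_\lambda)$ lies within a distance of $j\lambda$ which is independent of $j$ and $E$.

Finally, $G_1'$ is a product $\langle g_1'\rangle\cdots\langle g_l'\rangle$ of finitely many cyclic subgroups. Apply the above to each $g_i'$, and let $s_0$ be the product of all the elements of $kN_0$ used. A slope is determined by its values on the $g_i'$, which gives the finite set $\Phi$. Writing $e^{(i)}_\lambda$ for the idempotents attached to $g_i'$, we have
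$$e_\phi U(g_1'^{\,j_1}\cdots g_l'^{\,j_l})=\prod_{i=1}^lU(g_i'^{\,j_i})\,e^{(i)}_{\phi(g_i')}.$$
Adding the $l$ bounds gives $\kappa$. ∎

For a slope $\phi$ and $\kappa\ge0$, put
$$X_{\phi,\kappa}=\{m\in M\mid \|a-\phi(g')\|\le\kappa\ \text{ for all }g'\in G_1'\text{ and }a\in\operatorname{supp}(mg')\}.$$
Let $V_\kappa\subset(kG_1)^n$ consist of the vectors supported in the ball of radius $\kappa$ about 0. It is free of finite rank over $kG_0$ and over $kN_0$. Inside $V_\kappa$, the set $X_{\phi,\kappa}$ is defined by the left $kG_0$-linear equations
$$m(1-p)=0,\qquad (mU(g'))_a=0\quad\text{whenever }\|a-\phi(g')\|>\kappa.\tag{7}$$
In particular it is saturated over $kN_0$.

**Corollary 3.6.** *Some $X_{\phi,\kappa}$ is nonzero.*

*Proof.* Take $\Phi$ and $\kappa$ from Lemma 3.5, and suppose that $X_{\phi,\kappa}=0$ for all $\phi\in\Phi$. Descending chains of saturated submodules of $V_\kappa$ stabilize. So for each $\phi$, finitely many of the equations (7) give an injective map of free $kG_0$-modules, with matrix $P_\phi$ acting on row vectors.

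The Ore localization of $kG_0$ at $kN_0\setminus\{0\}$ is a crossed product of a division ring by a finite group, hence semisimple. The map splits over it. Clearing denominators, we get $P_\phi Q_\phi=s_\phi I$, with $Q_\phi$ a matrix over $kG_0$ and $0\ne s_\phi\in kN_0$.

By Lemma 3.4, choose a block $E$ in which $s_0\prod_\phi s_\phi$ is invertible. For each $\phi\in\Phi$, the equations (7) then have no nonzero solution in $E^n$. But by Lemma 3.5 the rows of $e_\phi$ are solutions, and $\sum e_\phi=p\ne0$ over $E$. This is a contradiction. ∎

## 4. Proof of Theorem 1.2

Let $M$ be an invertible $(kG,kG')$-bimodule, with $G\in\mathcal P$.

**4.1.** We first show that $G'\in\mathcal P$. The algebra $kG'$ is prime and Noetherian, of Krull dimension $h=h(G)$. So $G'$ has no nontrivial finite normal subgroup and satisfies the maximal condition on subgroups. By the Tits alternative, every quotient of $G'$ which is linear over $k$ is polycyclic-by-finite. By 1.3(a), such a quotient has Hirsch length at most $h$.

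We use two facts from the theory of algebraic hulls ([R, Chapter IV], [Ba, Appendix A]). In any finite dimensional representation of a polycyclic-by-finite group, the unipotent radical of the Zariski closure has dimension at most the Hirsch length. Equality holds for some representation. Let $\mathbf U$ and $\mathbf U'$ be the prounipotent radicals of the proalgebraic completions of $G$ and $G'$. Then $\dim\mathbf U=h$ and $\dim\mathbf U'\le h$.

For a proalgebraic group with Levi decomposition $\mathbf U\rtimes\mathbf S$, rational cohomology is $H^*(\operatorname{Lie}\mathbf U,-)^{\mathbf S}$. Its category of rational modules therefore has homological dimension $\dim\mathbf U$. In our case these are the categories of locally finite dimensional modules over $kG$ and $kG'$, and $M$ identifies them. Hence $\dim\mathbf U'=h$.

So some linear quotient of $G'$ has Hirsch length $h$, and its group algebra has Krull dimension $h$. A proper quotient of a prime Noetherian ring has smaller Krull dimension. This linear quotient is therefore $G'$ itself, and $G'\in\mathcal P$.

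**4.2.** We prove (a) by induction on $h(G)$. If $G=1$, then $kG'$ is finite dimensional, so $G'=1$ and $M=k$. Suppose that $G\ne1$. By Corollary 2.2 and 1.5(b), we may replace the two groups by $C_G(\Delta)$ and $C_{G'}(\Delta')$. Thus we may assume that $\Delta$ is central in $G$.

For a slope $\phi$, put $M_\phi=\bigcup_\kappa X_{\phi,\kappa}$. This is a $(kG_1,kG_1')$-sub-bimodule of $M$, with the following properties.

(a) *The sum of the $M_\phi$ is direct.* Suppose that $\sum m_\phi=0$. Choose $g'\in G_1'$ for which the finitely many points $\phi(g')$ are far apart. Then the vectors $m_\phi g'$ have disjoint supports, so they all vanish.

(b) *Each $M_\phi$ is saturated in $M$ over $kN$.* For $0\ne d\in kN$ and $\xi$ injective on $A$, we have $|dx|_\xi=|d|_\xi+|x|_\xi$. So $dm\in M_\phi$ implies $m\in M_\phi$.

(c) *For $g\in G$ and $g'\in G'$ we have $gM_\phi g'=M_{g\phi g'}$, where the groups act on $A$ and $A'$ by conjugation.* Right multiplication by $g'$ is given by a fixed matrix. Left multiplication by $g$ is conjugation of the entries followed by a fixed matrix. A fixed matrix moves supports by a bounded amount.

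Let $\Omega=\{\phi\mid M_\phi\ne0\}$. It is finite by (a), since $M$ has finite rank over $kN$. It is nonempty by Corollary 3.6. By (b) and (c), $\bigoplus_\Omega M_\phi$ is a reflexive sub-bimodule of $M$. By Lemma 2.4 it equals $zM$ for some $z\in k\Delta$. Then $z^{-1}M_\phi\subset M$, so $z^{-1}M_\phi\subset M_\phi$ by (b). Hence
$$M=\bigoplus_{\phi\in\Omega}M_\phi.\tag{8}$$

The groups $G/G_1$ and $G'/G_1'$ act freely on $\Omega$, and transitively by 1.5(a). Fix $\phi\in\Omega$. By 1.5(b), $M_\phi$ is an invertible $(kG_1,kG_1')$-bimodule, and it suffices to show that $M_\phi$ is standard.

Reduce (8) to any block and compare it with Lemma 3.3. The argument for (a) shows that all slopes of the block lie in $\Omega$. The image of $A'$ is the same for all members of $\Omega$, since they form one orbit under $G/G_1$. The last two assertions of Lemma 3.3 therefore give
$$\phi(A')=A.\tag{9}$$

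**4.3.** We now construct a grading of $M_\phi$. Fix $\kappa$ with $X_{\phi,\kappa}\ne0$. The group
$$H=\{(g,g')\in G_1\times G_1'\mid\deg g=\phi(g')\}$$
acts on $X_{\phi,\kappa}$ by $m\mapsto gmg'^{-1}$. Choose a nonzero $kH$-submodule $Y$ of least rank over $kN_0$. Replacing $Y$ by its saturation, we may assume that it is saturated in $V_\kappa$.

Order the group $A$, and let $a_0$ be the largest degree occurring in an element of $Y$. Consider the $m\in Y$ such that $a_0$ occurs in no element of the orbit $Hm$. They form a proper saturated $kH$-submodule of $Y$. It has smaller rank, so it is zero.

For each $a\in A$ choose $g_a\in G_1$ of degree $a$. We claim that the sum of the $g_aY$ is direct. Since $H$ is normal in $G_1\times G_1'$, it preserves each $g_aY$. In a nontrivial relation $\sum g_ay_a=0$, let $a$ be the largest index with $y_a\ne0$. After applying an element of $H$, we may assume that the degree $a+a_0$ occurs in that term. It occurs in no other term, which is a contradiction.

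By (9), each $g'\in G_1'$ belongs to some $(g,g')\in H$, and then $Yg'=gY$. So
$$M^\circ=\bigoplus_{a\in A}g_aY$$
is a sub-bimodule of $M_\phi$. Both $G_1/G_0$ and $G_1'/G_0'$ permute its summands simply transitively.

As a $kN$-module, $M^\circ$ is a finite direct sum of modules $kN\otimes_{kN_0}g_aY$. These are reflexive, since $g_aY$ is reflexive over $kN_0$ and $kN$ is flat over $kN_0$. Lemma 2.4, applied to $G_1$, gives $M^\circ\cong M_\phi$.

By 1.5(b), $Y$ is an invertible $(kG_0,kG_0')$-bimodule. Since $h(G_0)<h(G)$, it is standard by induction. Applying 1.5(b) twice, we find that $M_\phi$ and then $M$ are standard. This proves (a).

**4.4.** Part (b) follows from (a) by extending scalars to the algebraic closure of the fraction field of $R$.

For (c), apply (a) to $M=kG$, with $kG'$ acting through the given isomorphism. The basis element $u$ is then a unit, which gives the stated formula. By (a), the natural homomorphism
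$$\operatorname{Hom}(G,k^*)\rtimes\operatorname{Out}(G)\to\operatorname{Out}(kG)\subset\operatorname{Pic}(kG)$$
maps onto $\operatorname{Pic}(kG)$. Suppose that $g\mapsto\chi(g)\beta(g)$ is conjugation by a unit. By 1.3(c) that unit lies in $k^*G$, so $\chi=1$ and $\beta$ is inner. Hence the homomorphism is injective. ∎
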